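\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{rmk}{Remark}
\newtheorem{ex}{Example}[section]
\newcommand{\real}{\mathbb{R}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Sr}{\mathcal{S}_r}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}

\title{On the oracle efficiency of robust PCA\\ under a fixed proportion of outliers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This article determines what a small fixed proportion of outliers costs in high-dimensional principal component analysis (PCA). We consider $n$ observations in dimension $p$ with $p/n\to\gamma$. They follow a model with $r$ diverging spikes, except that a proportion $\eps$ are arbitrary points chosen independently of the rest. We prove that, for every $\gamma>0$ and all sufficiently small fixed $\eps$, the minimax excess reconstruction error is exactly $r\gamma/(1-\eps)$. This is the error of an oracle who knows the outliers, deletes them and applies PCA. We also locate the boundary of the phenomenon: for small $\eps$, the oracle risk is attainable when $\eps\log(1/\eps)/\gamma$ is below $(1-\log 2)/2$, and unattainable above this value. The optimal procedure, cross-variable PCA, rests on a random partition of the variables. It loses no efficiency on clean data, and it runs in polynomial time when $\gamma>1$. The same results hold for Huber's problem of estimating a Gaussian mean, where we also find the leading term of the cost beyond the boundary.
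\end{abstract}

\section{Introduction}\label{sec.intro}

PCA estimates the low-dimensional subspace that carries most of the variation of a random vector, and one bad observation is enough to ruin it. Robust versions of PCA avoid this failure, usually at some expense in accuracy. To measure the expense, let the indices of $X_1,\ldots,X_n\in\real^p$ be divided into unknown sets $\cI$ of inliers and $\cO$ of outliers, with $|\cO|\le m$ and $n_0=|\cI|$. The inliers follow the spiked model
\begin{equation}\label{model}
X_i=Lz_i+\xi_i,\quad i\in\cI,\qquad \theta I_r\preceq L^\top L\preceq\kappa\theta I_r .
\end{equation}
Here $L$ is an unknown $p\times r$ matrix, the $z_i$ have a fixed sub-Gaussian law with $\E z_iz_i^\top=I_r$, the $\xi_i$ are $N(0,I_p)$, and all these vectors are independent. The outliers are arbitrary fixed vectors, which may depend on $L$. By conditioning, this covers random outliers that are independent of the inliers, as in the model of Huber (1964). We fix $r$ and $\kappa>1$, treat $(r,\theta,m)$ as known, and let
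\begin{equation}\label{regime}
p/n\to\gamma\in(0,\infty),\qquad m/n\to\eps\in(0,1/2),\qquad \theta\to\infty\ \text{ at any rate}.
\end{equation}

The target is the leading eigen-subspace $\Sr={\rm span}(L)$, with projection $P$. An estimated rank-$r$ projection $\widehat P$ is assessed by its excess reconstruction error on a new inlier,
\[
\ell(\widehat P)=\tr\{(LL^\top+I)(P-\widehat P)\}=\|(I-\widehat P)L\|_F^2 .
\]
When the spikes are equal, this is proportional to the usual squared $\sin\Theta$ distance. The \emph{minimax risk} $R(\gamma,\eps)$ is the infimum of all $\rho$ for which some sequence of possibly randomized estimators satisfies $\sup\Pr\{\ell(\widehat P)>\rho\}\to0$. The supremum runs over $L$, $\cO$ and the outliers. An oracle who applies PCA to the inliers makes the first-order error $n_0^{-1}\sum_{\cI}\xi_iz_i^\top$, and so has loss $rp/n_0+o_p(1)$. We call $r\gamma/(1-\eps)$ the \emph{oracle risk}.

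Building on Yata and Aoshima (2010), Hung and Huang (2023) showed that some robustness is available with no loss of efficiency. Their product-PCA splits the sample at random. It is asymptotically equivalent to PCA on clean data, and it tends to preserve the ordering of the eigenvalues better under an infinitesimal contamination. Hung, Yeh and Huang (2024) studied it in proportional dimension, and Hung et al.\ (2025) extended it to other matrix means. Related proposals treat anomalous observations in factor models (Cen, Yan and Cho, 2026) and mean-shift contamination (Li, Li and Yao, 2026).

For a fixed proportion of arbitrary outliers, the known guarantees hold up to constant factors. Chen, Gao and Ren (2018) obtained the minimax rate $\max(p/n,\eps^2)$ for a Gaussian mean, together with its analogues for covariance matrices and PCA. Polynomial-time methods include those of Diakonikolas et al.\ (2019, 2023) and Jambulapati, Li and Tian (2020). For the mean, Dalalyan and Minasyan (2022) obtained the leading constant one, even against outliers that depend on the inliers, but only when $\eps\to0$. Donoho and Montanari (2015) computed the minimax variance at fixed $(\gamma,\eps)$ within the class of Huber's regression M-estimators, with contamination confined to the errors. We know of no earlier exact minimax risk for the mean or for $\Sr$ at fixed positive $(\gamma,\eps)$.

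\subsection{Motivating examples}

Well-placed outliers cannot be identified, and they do create bias, so the oracle risk may seem out of reach. Two calculations for the mean suggest otherwise.

\begin{ex}\label{ex.one}
Let the inliers be $N(\mu,I_p)$, let $|\cO|=m$, and write $\|\sum_{\cO}(X_i-\mu)\|^2=bmp$. Genuine observations would have $b\approx1$. The mean of all $n$ points has mean squared error $(n_0+bm)p/(n_0+m)^2$, which is at most the oracle's $p/n_0$ if and only if
\[
b\le 2+m/n_0 .
\]
Thus outliers with $b<2$ pay for their own bias, because they also enlarge the denominator.
\end{ex}

\begin{ex}[continued from Example~\ref{ex.one}]\label{ex.two}
Which bounds on $b$ can be enforced without rejecting clean data? Define
\begin{equation}\label{def.t}
g(b)=b-1-\log b,\qquad t=\frac{\eps\log(1/\eps)}{\gamma},\qquad t^*=\frac{g(2)}2=\frac{1-\log2}{2}\approx0.153 .
\end{equation}
A given group of $m$ inliers reaches the level $b>1$ with probability about $e^{-pg(b)/2}$, and for small $\eps$ there are about $e^{pt}$ groups. A search over groups can therefore impose a level below $2$ when $t<t^*$. A cheaper check uses the largest sample eigenvalue. By the transition of Baik, Ben Arous and P\'ech\'e (2005), it reacts once $b>1+\gamma^{-1/2}$, and this level is below $2$ when $\gamma>1$.
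\end{ex}

These calculations ignore two effects, each as large as the gain in Example~\ref{ex.one}. First, a rule that suppresses outliers also suppresses some inliers, and an outlier that has been removed cannot repay that loss. Second, the choice of the retained outliers depends on the noise of the inliers, so the two sources of error can line up. Our procedure is designed to remove both effects.

\subsection{Contribution and organization}

We propose cross-variable PCA (XV-PCA) and show that the thresholds in Example~\ref{ex.two} can be reached. For small fixed $\eps$, the findings are as follows.
\begin{enumerate}
\item[(A)] If $t<t^*$, the loss of XV-PCA is at most $rp/n_0+o_p(1)$, for any set of at most $m$ outliers. It is as efficient as PCA on clean data, and as efficient as the oracle on contaminated data. Hence $R(\gamma,\eps)=r\gamma/(1-\eps)$. When $\gamma>1$, this is achieved in polynomial time.
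\item[(B)] If $t>t^*$, no estimator attains the oracle risk.
\end{enumerate}
The identity in (A) is exact at fixed $\eps$, with no remainder term in $\eps$.

Several ingredients come from earlier work. Choosing weights under an eigenvalue constraint follows Diakonikolas et al.\ (2019) and Cheng, Diakonikolas and Ge (2019). The random deletion in our pilot fit is modeled on Xu, Caramanis and Mannor (2013). Holding out variables appears in Owen and Perry (2009), and we use it in the manner of cross-fitting (Chernozhukov et al., 2018). Canonne et al.\ (2023) showed, for testing, that outliers chosen independently of the inliers are less harmful than adaptive ones. The proof of (B) uses the planting argument of Achlioptas and Coja-Oghlan (2008), and is related to the sharp thresholds for sparse signals in Banks et al.\ (2018) and Niles-Weed and Zadik (2020).

Section~\ref{sec.method} defines XV-PCA and states its oracle efficiency. Section~\ref{sec.optimal} gives the lower bounds and the results for the mean. Section~\ref{sec.discussion} discusses what remains open. The proofs are in the Appendix.

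\section{The Proposed Method: Cross-Variable PCA}\label{sec.method}

XV-PCA divides the variables at random into $K$ blocks. Each block of rows of $L$ is estimated from all $n$ observations, with weights computed from the other $K-1$ blocks. For the inliers, the noise in the held-out block is independent of the weights. The outliers span a space of dimension at most $m\ll p$, on which a random partition nearly preserves lengths up to scale. A bound on the outliers in the other blocks therefore carries over to the held-out block.

Fix $\eta\in(0,t^*)$, and put $K=\lceil3/\eta\rceil$, $\beta=\eps^{2/3}$ and $\omega=\sqrt n+\sqrt p$. Let $\|\cdot\|$ denote the operator norm, and let $[n]=\{1,\ldots,n\}$. For vectors $a=(a_i)$, weights $w\in[0,1]^n$ and $T\subseteq[n]$, write
\[
\|a\|_{w,T}=\Big\|\sum_{i\in T}w_ia_ia_i^\top\Big\|^{1/2}.
\]

\hrule\vspace{0.2cm}
\noindent{\bf Algorithm (Implementation of XV-PCA)}
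\vspace{0.2cm}\hrule
\begin{enumerate}
\item \emph{Partition.} Split a uniformly random orthonormal basis of $\real^p$ into $K$ groups whose sizes differ by at most one, with projections $Q_1,\ldots,Q_K$. For each $k$, run Steps 2 and 3 on $x_i=(I-Q_k)X_i$, with $d=p-{\rm rank}(Q_k)-r$.

\item \emph{Pilot fit.} Start from $S=[n]$, and let $x_S$ be the matrix with rows $x_i^\top$, $i\in S$. While its $(r+1)$th singular value exceeds $3\omega$, delete a random $i\in S$. The probability of $i$ is proportional to the squared norm of row $i$ in the matrix of the $r+1$ leading left singular vectors. Next, let $\Gamma_0$ hold the $r$ leading right singular vectors of $x_S$, and delete all $i$ with $\|\Gamma_0^\top x_i\|^2>\theta\eps^{-1/3}$. Let $\widetilde\Gamma$ hold the $r$ leading right singular vectors of what remains. For \emph{every} $i\in[n]$, define the score and the residual
\[
u_i=\theta^{-1/2}\widetilde\Gamma^\top x_i,\qquad e_i=(I-\widetilde\Gamma\widetilde\Gamma^\top)x_i .
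\]

\item \emph{Weights.} Maximize $\sum_iw_i\|u_i\|^2$ over $w\in[0,1]^n$ subject to
\begin{equation}\label{con.basic}
\sum_i(1-w_i)\le m,\qquad \max_{|T|\le m}\sum_{i\in T}w_i\|u_i\|^2\le\beta n,
\end{equation}
and to one further constraint. The \emph{subset version} requires
\begin{equation}\label{con.subset}
\|e\|_{w,T}^2\le d\,b_{|T|}\quad\text{whenever }|T|\le m,
\end{equation}
where $b_j>1$ solves $g(b_j)=\eta+2j\log(n/m)/d$. The \emph{spectral version} requires
\begin{equation}\label{con.spectral}
\|e\|_{w,[n]}^2\le d\,\varphi(2-\eta/10),\qquad\text{where }\ \varphi(x)=x+\frac nd\cdot\frac{x}{x-1}.
\end{equation}
With the resulting weights, set $A_k=\sum_iw_iX_iu_i^\top$.

\item \emph{Integration.} Report the projection $\widehat P$ onto the span of $\widehat L=\sum_{k=1}^KQ_kA_k(A_1^\top A_k)^{-1}$.
\end{enumerate}
\hrule\vspace{0.4cm}

If a step is undefined, the output is arbitrary. Both programs in Step 3 are convex. The subset version has exponentially many constraints, whereas the spectral version is a semidefinite program of polynomial size. An error of $o(n)$ in the objective does not affect the analysis.

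\begin{thm}[Oracle efficiency of XV-PCA]\label{thm.upper}
Assume (\ref{model}) and (\ref{regime}). There is $\eps_0>0$, depending only on $\eta$, $r$, $\kappa$ and the law of $z_i$, such that the following holds for $\eps\le\eps_0$. Suppose that either
\begin{enumerate}
\item[(a)] $t\le t^*-\eta$ and the subset version is used, or
\item[(b)] $\gamma\ge1+\eta$ and the spectral version is used.
\end{enumerate}
Then, uniformly over $L$ and over all sets of at most $m$ outliers,
\[
\ell(\widehat P)\le \frac{rp}{n_0}+o_p(1).
\]
\end{thm}

The bound involves the actual number $n_0$ of inliers, which the procedure does not know. In particular, guarding against $m$ outliers costs nothing when there are none.

The main step of the proof is an exchange argument. From any feasible $w$, one can restore all inliers to weight one and shrink the weights of the outliers by a factor $1-\alpha$, with $\alpha$ small, without losing feasibility. Optimality then gives
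\begin{equation}\label{exchange}
\sum_{i\in\cI}(1-w_i)\|u_i\|^2\le\alpha\sum_{i\in\cO}w_i\|u_i\|^2 .
\end{equation}
The usual analysis of a filter charges the lost inliers to the outliers that are removed. Inequality (\ref{exchange}) charges them to the outliers that are \emph{retained}, and by Example~\ref{ex.one} these are able to pay.

\section{The Optimality of XV-PCA}\label{sec.optimal}

\subsection{The minimax risk and its phase transition}

The next theorem shows that neither the risk in Theorem~\ref{thm.upper} nor the constant $t^*$ can be improved.

\begin{thm}\label{thm.lower}
Assume (\ref{model}) and (\ref{regime}).
\begin{enumerate}
\item[(a)] $R(\gamma,\eps)\ge r\gamma/(1-\eps)$ for all $(\gamma,\eps)$.
\item[(b)] For each $\eta>0$ there is $\eps_0>0$, not depending on $\gamma$, such that $R(\gamma,\eps)>r\gamma/(1-\eps)$ whenever $\eps\le\eps_0$ and $t\ge t^*+\eta$.
\end{enumerate}
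\end{thm}

Since $\eps\log(1/\eps)$ is increasing near zero, the two theorems immediately give the following conclusion.

\begin{cor}[Exact minimax risk]\label{cor.exact}
Let $\eps^*(\gamma)$ be the largest number in $[0,1/2]$ such that
\[
R(\gamma,\eps)=\frac{r\gamma}{1-\eps}\qquad\text{for all }0<\eps<\eps^*(\gamma).
\]
Then $\eps^*(\gamma)>0$ for every $\gamma>0$, and
\[
\lim_{\gamma\to0}\frac{\eps^*(\gamma)\log\{1/\eps^*(\gamma)\}}{\gamma}=\frac{1-\log2}{2}.
\]
\end{cor}

For small $\eps$, the quantity $m\log(n/m)$ is approximately the entropy of the set of outliers. Corollary~\ref{cor.exact} says that knowing this set has no minimax value until its entropy exceeds about $0.153p$. In this sense, a higher dimension makes robustness cheaper.

\subsection{Huber's location problem}

Let the inliers now be $N(\mu,I_p)$ with $\mu\in\real^p$ unrestricted, and let $R_{\rm mean}(\gamma,\eps)$ be the minimax risk for the loss $\|\widehat\mu-\mu\|^2$. The $z_i$ in (\ref{model}) need not be centered, so this problem reduces to PCA with $r=1$ and $z_i=1$ after one coordinate is appended.

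\begin{thm}\label{thm.mean}
\begin{enumerate}
\item[(a)] Theorems~\ref{thm.upper} and \ref{thm.lower} and Corollary~\ref{cor.exact} hold for the mean, with $r=1$ and with the estimator derived from XV-PCA in Appendix~\ref{app.mean}.
\item[(b)] Fix $t>0$, and let $b(t)>1$ solve $g(b)=2t$. As $\eps\to0$ with $\gamma=\eps\log(1/\eps)/t$,
\[
R_{\rm mean}(\gamma,\eps)=\frac{\gamma}{1-\eps}+\gamma\eps\big[\max\{b(t)-2,\,0\}+o(1)\big].
\]
\end{enumerate}
\end{thm}

For large $t$ we have $b(t)\sim2t$, so the excess over the oracle risk is about $2\eps^2\log(1/\eps)$. The term $\eps^2$ in the minimax rate thus describes the cost of contamination correctly on neither side of the transition.

\begin{rmk}\label{rmk.comp}
We expect that the condition $\gamma>1$ cannot be relaxed for polynomial-time methods, but we do not prove this. If $\gamma<1$, use the construction of Appendix~\ref{app.lower} for the mean, with $k=m$ and $2<b<1+\gamma^{-1/2}$. The data then form two Gaussian clusters whose separation is below the spectral threshold. By (\ref{bayes}), for small $\eps$ an estimator with the oracle risk yields a direction that is correlated with the difference of the cluster means. This task is believed to be computationally hard. See Lesieur et al.\ (2016) and Even, Giraud and Verzelen (2025) for evidence in the case of balanced clusters.
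\end{rmk}

\section{Discussion}\label{sec.discussion}

Hung and Huang (2023) sought robustness that costs nothing on clean data. We have shown that, in high dimension, it can also cost nothing on contaminated data, beyond the observations that the outliers replace. Our results are asymptotic, and we have not studied them numerically. Three questions remain open.
\begin{itemize}
\item {\bf Larger contamination.} The constant $\eps_0$ is not made explicit, and $\eps^*(\gamma)$ is determined sharply only as $\gamma\to0$. The whole curve is unknown, as is the exact risk above it.
\item {\bf Weak spikes.} The assumption $\theta\to\infty$ makes the scores asymptotically observable. With bounded spikes, outliers can also cancel part of the signal variance, and we do not expect the oracle risk to be attainable.
\item {\bf Other noise and other adversaries.} The partition of the variables uses isotropic Gaussian noise. The exchange argument uses the independence of outliers and inliers. An unknown noise covariance, or outliers chosen after seeing the inliers, would need different arguments.
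\end{itemize}

\appendix

\section{Proof of Theorem~\ref{thm.upper}}\label{app.upper}

We use four standard facts. For the first two see Vershynin (2018), and for the third see Bai and Silverstein (2010).
\begin{enumerate}
\item[(F1)] The singular values of an $N\times j$ standard Gaussian matrix, $j\le N$, lie within $\sqrt j+s$ of $\sqrt N$ with probability at least $1-2e^{-s^2/2}$.
\item[(F2)] Let $G$ be a symmetric $d\times d$ random matrix whose law is invariant under orthogonal conjugation, and let $V$ be a fixed subspace of dimension at most $j\le d$. With probability at least $1-2e^{-j}$, every unit $y\in V$ satisfies $|y^\top Gy-\tr G/d|\le C\|G\|\sqrt{j/d}$. This is concentration on the sphere combined with a net.
\item[(F3)] Let $F$ be an $N\times d$ standard Gaussian matrix with $N/d\to y\in(0,1)$. Let $x>1+\sqrt y$ and $\phi=x+yx/(x-1)$. Then, in probability, $\|F\|^2/d\to(1+\sqrt y)^2<\phi$ and $\tr(d\phi I-F^\top F)^{-1}\to1/x$.
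\item[(F4)] If $a_1,\ldots,a_n\in\real^r$ are i.i.d.\ sub-Gaussian, then with probability tending to one, $\sum_J\|a_i\|^2\le C|J|\log(en/|J|)$ for all nonempty $J$. This follows from Jensen's inequality and the law of large numbers for $\exp(c\|a_i\|^2)$.
\end{enumerate}

Fix $\bar t\ge1$. We treat together the subset version with $t\le\bar t$ and the spectral version with $\gamma\ge1+\eta$, for which $t\le1$. In the subset version let $b=\lim b_m$, so that $g(b)=\eta+2tK/(K-1)$. In the spectral version let $b=2-\eta/10$.

The constants $C,c>0$ depend only on $\eta,\bar t,r,\kappa$ and the law of $z_i$. A constant $\alpha\in(0,\eta/20)$ will be chosen in terms of the same quantities. The letter $\delta$ denotes positive numbers that may depend on $\alpha$ and that tend to zero with $\eps$, uniformly in $\gamma$. The symbols $o$ and $O$ refer to $n\to\infty$ with $(\gamma,\eps)$ fixed, along an arbitrary sequence of matrices $L$ and outliers. All assertions are made for sufficiently small $\eps$ and with probability tending to one. Since $t\le\bar t$,
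\begin{equation}\label{sizes}
m\log(n/m)\le Cp,\qquad m\le\delta p,\qquad\beta^2n\le\delta p,\qquad m\log(n/m)\le\delta\beta n .
\end{equation}

Fix a block and write $Q=Q_k$. By (F2),
\begin{equation}\label{JL}
\|Qy\|^2\le(K^{-1}+\delta)\|y\|^2\quad\text{for all }y\in{\rm span}\{\Sr,\ X_i:i\in\cO\}.
\end{equation}
We condition on such a $Q$. Let $L'=(I-Q)L$, whose squared singular values lie in $[\theta/2,\kappa\theta]$. Let $P'$ project onto its span, and define the true residuals $f_i=(I-P')x_i$. They lie in a fixed space that we identify with $\real^d$. For inliers they are i.i.d.\ $N(0,I_d)$ and independent of the $z_i$. For outliers they span a fixed subspace $V$ of dimension at most $m$.

Capital letters $X,U,E,F$ denote the matrices with rows $X_i^\top,u_i^\top,e_i^\top,f_i^\top$, and subscripts select rows. The matrices $Z$ and $\Xi$ have rows $z_i^\top$ and $\xi_i^\top$, $i\in\cI$. Let $\Pi_Z$ project onto the column space of $Z$. Define $\bar F=(I-\Pi_Z)F_\cI$, with rows $\bar f_i^\top$, and put $\bar f_i=f_i$ for $i\in\cO$.

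\subsection{The pilot fit}

\begin{lem}\label{lem.pilot}
Let $M=\theta^{-1/2}\widetilde\Gamma^\top L$.
\begin{enumerate}
\item[(a)] The singular values of $M$ lie in $[1/2,\sqrt\kappa]$, and $\|U_\cI-ZM^\top\|=o(\sqrt n)$.
\item[(b)] For all $w$ satisfying (\ref{con.basic}) and all $|T|\le m$, we have $\|e-f\|_{w,T}\le\delta\sqrt d+o(1)\|e\|_{w,T}$.
\item[(c)] If $\gamma\ge1$, then for all such $w$ we also have $\|e-\bar f\|_{w,[n]}\le\delta\sqrt d+o(1)\|e\|_{w,[n]}$.
\end{enumerate}
\end{lem}

\begin{proof}
By (F1), $\|\Xi\|\le2\omega$. During the deletion loop, the span of the $r+1$ leading right singular vectors contains a unit vector $a$ orthogonal to the columns of $L'$. We have $\|x_Sa\|>3\omega$, while the inlier part of $x_Sa$ has norm at most $2\omega$. So the leading left singular space contains a unit vector with squared mass at least $5/9$ on $\cO$. Each deletion therefore removes an outlier with conditional probability at least $5/\{9(r+1)\}$, and the loop ends within $4(r+1)m$ steps.

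For the second deletion, use $\|\Gamma_0^\top x_i\|\le\sqrt{\kappa\theta}\|z_i\|+\|\Gamma_0^\top\xi_i\|$ and $\sum_\cI\|\Gamma_0^\top\xi_i\|^2\le4r\omega^2=o(\theta n)$. At most $m$ inliers have $\|z_i\|^2>\eps^{-1/3}/(4\kappa)$, so at most $m+o(n)$ more inliers are deleted. The final set $S$ thus satisfies $|\cI\setminus S|\le(4r+6)m$. It also satisfies $\|E_S\|\le3\omega$, since deleting rows does not increase singular values.

Let $\widetilde P=\widetilde\Gamma\widetilde\Gamma^\top$. By (F4), the smallest singular value of $Z_{S\cap\cI}$ is at least $\sqrt n/2$. Moreover $\|Z_{S\cap\cI}L'^\top(I-\widetilde P)\|\le5\omega$. Hence $\|(I-\widetilde P)L'\|\le10\omega/\sqrt n=O(1)$. This proves (a), because $M=\theta^{-1/2}\widetilde\Gamma^\top L'$ and $U_\cI-ZM^\top=\theta^{-1/2}\Xi\widetilde\Gamma$. It also shows that $\|E_\cI\|\le C\omega$, and that $D_0=(I-\widetilde P)P'$ has norm $o(1)$.

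By the two deletion rules, $\|x_{S\cap\cO}\|\le(m\theta\eps^{-1/3})^{1/2}+3\omega$, so $\|U_{S\cap\cO}\|\le C\sqrt{\beta n}$. By (a), (F4) and (\ref{sizes}), the same bound holds for $U_{\cI\setminus S}$. The normal equation $U_S^\top E_S=0$ now gives $\|U_\cI^\top E_\cI\|\le C\omega\sqrt{\beta n}$. If $\Pi_U$ projects onto the column space of $U_\cI$, it follows that
\[
\|\Pi_UE_\cI\|\le C\omega\sqrt\beta,\qquad\|\Pi_U-\Pi_Z\|=o(1).
\]
Since $x_i=e_i+\sqrt\theta\,\widetilde\Gamma u_i$, we have
\begin{equation}\label{FE}
F=E(I-D_0)+U\Delta^\top,\qquad\text{where }\Delta=\sqrt\theta\,(I-P')\widetilde\Gamma .
\end{equation}
Apply $I-\Pi_U$ and $\Pi_U$ to the inlier rows of (\ref{FE}), and note that $\|\Pi_ZF_\cI\|\le2\sqrt p$ by (F1). This yields
\[
\|E_\cI-\bar F\|\le C\omega\sqrt\beta,\qquad\sqrt n\,\|\Delta\|\le C(\sqrt p+\omega\sqrt\beta).
\]
By (\ref{sizes}), $\beta n\|\Delta\|^2\le C(\beta p+\beta^2n)\le\delta d$. Part (b) now follows from (\ref{FE}) and (\ref{con.basic}). Part (c) follows from (b) with $T=\cO$, since $\omega\le C\sqrt d$ when $\gamma\ge1$.
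\end{proof}

\subsection{The exchange argument}

The next lemma explains the thresholds $b_j$. They grow just fast enough to absorb the worst inliers that can be added to a group.

\begin{lem}\label{lem.add}
In the subset version there is $c_1>0$, depending only on $(\alpha,\eta,\bar t)$, with the following property. For all $J\subseteq\cI$ and $j\ge0$ with $j+|J|\le m$, and every positive semidefinite $\Psi$ with range in $V$ and $\|\Psi\|\le(1-\alpha/2)b_jd$,
\[
\Big\|\Psi+\sum_{i\in J}f_if_i^\top\Big\|\le(1-c_1)\,b_{j+|J|}\,d .
\]
\end{lem}

\begin{proof}
Put $s=\max\{1,(1-\alpha/2)b_j\}$ and $B=(1-2c_1)b_{j+|J|}$. All the $b_j$ lie in a fixed compact subset of $(1,\infty)$. Hence $g(s)\le g(b_j)-2c_2$ for some $c_2>0$. Choose $c_1$ so that $B>1$ and $g(B)\ge g(b_{j+|J|})-c_2$.

The norm to be bounded is at most the supremum of $\|v\|^2$, where $v=a_0y+\sum_Ja_if_i$, over unit vectors $(a_0,(a_i))$ and $y\in V$ with $\|y\|^2\le sd$. For fixed choices, $v\sim N(a_0y,(1-a_0^2)I_d)$. With $B_0=1+(B-1)a_0^2$, a Gaussian integral gives
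\[
B^{-d/2}\,\E\exp\{(1-B^{-1})\|v\|^2/2\}=B_0^{-d/2}\exp\{(1-B_0^{-1})\|y\|^2/2\}\le e^{dg(s)/2}.
\]
By Markov's inequality and the definition of $b_j$,
\[
\Pr(\|v\|^2\ge Bd)\le e^{-d\{g(B)-g(s)\}/2}\le(m/n)^{|J|}e^{-c_2d/2}.
\]
It suffices to let $(a_0,(a_i))$ and $y/\sqrt d$ range over nets whose mesh is a small multiple of $c_1$. There are at most $(C/c_1)^{2m+1}$ such pairs. There are at most $m+1$ values of $j$, and $\sum_J(m/n)^{|J|}\le e^m$. Since $m\le\delta d$, the union bound tends to zero.
\end{proof}

\begin{lem}\label{lem.exchange}
The program in Step 3 is feasible. Every feasible $w$ satisfies $\|f\|_{w,\cO}^2\le(b+\alpha)d$, and the vector $w'$ equal to $1$ on $\cI$ and to $(1-\alpha)w$ on $\cO$ is also feasible. Consequently, the maximizer satisfies (\ref{exchange}).
\end{lem}

\begin{proof}
The first inequality in (\ref{con.basic}) is clear for $w'$. By Lemma~\ref{lem.pilot}(a), (F4) and (\ref{sizes}), any $m$ inliers have $\sum\|u_i\|^2\le\alpha\beta n$. This gives the second inequality, so Lemma~\ref{lem.pilot} applies to both $w$ and $w'$. The verification of the constraints also applies to the indicator of $\cI$, with $\Psi=0$ below. This proves that the program is feasible.

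\emph{Subset version.} For $T_0\subseteq\cO$, Lemma~\ref{lem.pilot}(b) and (\ref{con.subset}) give $\|f\|_{w,T_0}^2\le(b_{|T_0|}+\delta)d$. Taking $T_0=\cO$ proves the stated bound. For $|T|\le m$, apply Lemma~\ref{lem.add} with $J=T\cap\cI$, $j=|T\cap\cO|$ and $\Psi=\sum_{T\cap\cO}w_i'f_if_i^\top$. It gives $\|f\|_{w',T}^2\le(1-c_1)b_{|T|}d$. By Lemma~\ref{lem.pilot}(b), $w'$ satisfies (\ref{con.subset}).

\emph{Spectral version.} The choice of $K$ gives $\sqrt{n/d}\le1-\eta/5$. Hence, on $[b-\alpha,b+\alpha]$, we have $\varphi'\ge c$ and $\varphi\ge(1+\sqrt{n/d})^2+c$. For $x\in\{b-\alpha/2,\ b+\alpha/8\}$, let $G_x=\{d\varphi(x)I-\bar F^\top\bar F\}^{-1}$. The matrix $\bar F^\top\bar F$ is Wishart with $n_0-r$ degrees of freedom, and $n-n_0\le\delta d$. By (F3) and (F2),
\begin{equation}\label{resolvent}
0\prec G_x\preceq(C/d)I,\qquad|d\,y^\top G_xy-1/x|\le\delta\quad\text{for all unit }y\in V .
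\end{equation}

Given $Z$, the law of $\bar FG_x$ is invariant under rotations of the range of $I-\Pi_Z$. The subspace $\bar FG_xV$ is therefore distributed as the column space of $(I-\Pi_Z)\Omega$, where $\Omega$ is standard Gaussian with at most $m$ columns. By (F1) and a union bound, this matrix has smallest singular value at least $\sqrt n/2$, and any $m$ of its rows have norm at most $C\{m\log(n/m)\}^{1/2}$. Also $\|\bar FG_x\|\le C/\sqrt d$ and $\sum_i(1-w_i)\le m$. It follows that
\begin{equation}\label{deloc}
\sum_{i\in\cI}(1-w_i)(\bar f_i^\top a)^2\le\delta d\qquad\text{whenever }a=dG_xy\text{ for a unit }y\in V .
\end{equation}

Let $\Psi=\sum_\cO w_if_if_i^\top$, and suppose that $\|\Psi\|>(b+\alpha/4)d$. Take a leading unit eigenvector $y$ of $\Psi$, and put $x=b+\alpha/8$ and $a=dG_xy$. By (\ref{resolvent}), $\|a\|\ge a^\top y\ge1/x-\delta$, and
\[
a^\top(\bar F^\top\bar F+\Psi)a-d\varphi(x)\|a\|^2\ge-d\,a^\top y+\|\Psi\|(a^\top y)^2\ge0 .
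\]
Together with (\ref{deloc}), this gives $\|\bar f\|_{w,[n]}^2\ge\{\varphi(x)-\delta\}d$. But (\ref{con.spectral}) and Lemma~\ref{lem.pilot}(c) give $\|\bar f\|_{w,[n]}^2\le\{\varphi(b)+\delta\}d$, a contradiction. Thus $\|\Psi\|\le(b+\alpha/4)d$.

It follows that $(1-\alpha)\|\Psi\|\le(b-3\alpha/4)d$. With $x=b-\alpha/2$, (\ref{resolvent}) implies $(1-\alpha)\|\Psi^{1/2}G_x\Psi^{1/2}\|\le1$, that is, $\bar F^\top\bar F+(1-\alpha)\Psi\preceq d\varphi(x)I$. Since $\varphi(x)\le\varphi(b)-c\alpha/2$, Lemma~\ref{lem.pilot}(c) shows that $w'$ satisfies (\ref{con.spectral}).

Finally, comparing the objective at the maximizer $w$ and at $w'$ gives (\ref{exchange}).
\end{proof}

\subsection{The loss}

For block $k$, let $w$ be the maximizer, and put $y_i=M^{-1}u_i$ and $h_k=\sum_\cO w_i\|y_i\|^2$. The number $h_k$ measures how much of the outliers is retained.

\begin{prop}\label{prop.upper}
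If $\alpha$, and then $\eps$, are sufficiently small, then
\[
\ell(\widehat P)\le\frac p{n_0}\Big\{r+\Big(b-2+\frac\eta{20}\Big)\frac1K\sum_{k=1}^K\frac{h_k}{n_0}\Big\}+o_p(1).
\]
\end{prop}

\begin{proof}
Fix a block. Write $h=h_k$ and $W={\rm diag}(w)$, let $Y$ have rows $y_i^\top$, and put $G=Y^\top WY$. By Lemma~\ref{lem.pilot}(a), (\ref{con.basic}) and (\ref{exchange}),
\begin{equation}\label{hbounds}
\|Y_\cI-Z\|=o(\sqrt n),\qquad h\le C\beta n,\qquad\sum_\cI(1-w_i)\|y_i\|^2\le C\alpha h .
\end{equation}
Hence $G=n_0(I+H)+o(n)$, where $n_0H=\sum_\cO w_iy_iy_i^\top-\sum_\cI(1-w_i)y_iy_i^\top$. We have $\tr H\ge(1-C\alpha)h/n_0$ and $\|H\|_F\le Ch/n_0\le\delta$. Expanding $(I+H)^{-2}$ gives
\begin{equation}\label{Gbounds}
n_0^2\tr G^{-2}\le r-(2-C\alpha-\delta)h/n_0+o(1),\qquad n_0\|G^{-1}\|\le1+\delta .
\end{equation}

\emph{The outliers in the held-out block.} Let $v=\sum_\cO a_i\sqrt{w_i}X_i$ with $\|a\|=1$. There is $q\in\real^r$ with $(I-Q)(v-Lq)=\sum_\cO a_i\sqrt{w_i}f_i$. By Lemma~\ref{lem.exchange} and (\ref{JL}),
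\[
\|(I-P)v\|^2\le\|v-Lq\|^2\le\frac{(b+\alpha)d}{1-K^{-1}-\delta}.
\]
Applying (\ref{JL}) once more, to $(I-P)v$, we obtain
\begin{equation}\label{transfer}
\|W_\cO^{1/2}X_\cO(I-P)\|^2\le Cp,\qquad\|W_\cO^{1/2}X_\cO(I-P)Q\|^2\le(b+\alpha+\delta)p/K .
\end{equation}
In particular, $\|W^{1/2}X(I-P)\|=O(\sqrt n)$.

\emph{Reduction to a linear error.} Let $L^+=(L^\top L)^{-1}L^\top$. Since $\widetilde\Gamma^\top x_i=\widetilde\Gamma^\top X_i$, we have $y_i=L^+X_i+\theta^{-1/2}M^{-1}\widetilde\Gamma^\top(I-P)X_i$. Therefore
\begin{equation}\label{scores}
\|W^{1/2}\{Y-X(L^+)^\top\}\|=o(\sqrt n).
\end{equation}
It follows that $A_kM^{-\top}=X^\top WY=L\{G+o(n)\}+(I-P)X^\top WY$. So $A_k$ equals $L+N_k$ times an invertible $r\times r$ matrix, where
\[
L^\top N_k=0,\qquad N_k=(I-P)X^\top WYG^{-1}+o(1)=O(1).
\]
Consequently
\[
A_k(A_1^\top A_k)^{-1}A_1^\top L=(L+N_k)\{I+(L^\top L)^{-1}N_1^\top N_k\}^{-1}=L+N_k+o(1).
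\]
Thus $\widehat LA_1^\top L=L+\sum_kQ_kN_k+o(1)$. The columns of this matrix lie in the range of $\widehat P$, so
\begin{equation}\label{blocks}
\ell(\widehat P)\le\sum_{k=1}^K\|Q_kN_k\|_F^2+o(1).
\end{equation}

\emph{The error in one block.} Write $Q(I-P)X^\top WY=T_1+T_2+T_3$, where
\[
T_1=Q\,\Xi^\top W_\cI Y_\cI,\qquad T_2=Q(I-P)X_\cO^\top W_\cO Y_\cO,\qquad T_3=-QP\,\Xi^\top W_\cI Y_\cI .
\]
Condition on $Z$, on $\Xi(I-Q)$ and on the random deletions. This fixes $W$, $Y$, $G$ and $T_2$, while the $Q\xi_i$ remain independent standard Gaussian vectors in the range of $Q$. In a basis of that range, the rows of $T_1G^{-1}$ are i.i.d.\ centered Gaussian with covariance $G^{-1}Y_\cI^\top W_\cI^2Y_\cI G^{-1}\preceq\{n_0+o(n)\}G^{-2}$. Hence
\[
\|T_1G^{-1}\|_F^2\le(p/K)\,n_0\tr G^{-2}+o_p(1).
\]
The inner product of $T_1G^{-1}$ with the fixed bounded matrix $T_2G^{-1}$ is $O_p(n^{-1/2})$. The same holds for its inner product with $T_3G^{-1}$, a bounded matrix whose columns lie in the fixed space $Q\Sr$ of dimension at most $r$.

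By (\ref{transfer}), $\|T_2\|_F^2\le(b+\alpha+\delta)hp/K$. For $T_3$, note that $\|P\,\Xi^\top Y_\cI\|=o(n)$ by (\ref{hbounds}) and the independence of $\Xi$ and $Z$. By the Cauchy--Schwarz inequality, (F4), (\ref{sizes}) and (\ref{hbounds}),
\[
\|P\,\Xi^\top(I-W_\cI)Y_\cI\|_F^2\le\sum_\cI(1-w_i)\|P\xi_i\|^2\sum_\cI(1-w_i)\|y_i\|^2\le C\alpha ph .
\]
So $\|T_2+T_3\|_F^2\le(b+C\sqrt\alpha+\delta)hp/K+o(n^2)$. Combining these bounds with (\ref{Gbounds}),
\[
\|Q_kN_k\|_F^2\le\frac p{Kn_0}\Big\{r+(b-2+C\sqrt\alpha+\delta)\frac{h_k}{n_0}\Big\}+o_p(1).
\]
Choose $\alpha$, and then $\eps$, so that $C\sqrt\alpha+\delta\le\eta/20$, and apply (\ref{blocks}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.upper}]
In case (a), $g(b)\le2t^*-\eta+2t^*/(K-1)\le g(2)-\eta/2$. Since $g'\le1/2$ on $[1,2]$, this gives $b\le2-\eta$. In case (b), $b=2-\eta/10$. In both cases the coefficient of $h_k\ge0$ in Proposition~\ref{prop.upper} is negative. The sequence of matrices $L$ and outliers was arbitrary, which gives the uniformity.
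\end{proof}

\section{Proof of Theorem~\ref{thm.lower}}\label{app.lower}

The notation of this appendix is separate from that of Appendix~\ref{app.upper}. We first show that a planted group below the level found in Example~\ref{ex.two} reveals almost nothing about its direction.

\begin{lem}\label{lem.hidden}
Fix $x,c,\nu>0$ and $t_0>g(1+x)/2$. Let $T$ be a uniformly random $k$-subset of an index set $\mathcal C$ with $|\mathcal C|\ge cn$. Let $v\sim N(0,xI_d)$ and $\zeta_i\sim N(0,I_d)$, all independent, and observe
\[
Y_i=k^{-1/2}v\,1\{i\in T\}+\zeta_i,\qquad i\in\mathcal C .
\]
Suppose that $k\log(n/k)/d\to t_0$ and $k/n\to\eps'$, where $\eps'>0$ is sufficiently small in terms of $(x,c,\nu,t_0)$. Then every projection $\Pi$ of rank at most $r$, computed from $Y$ and independent randomness, satisfies $\E(\|\Pi v\|^2/\|v\|^2)\le\sqrt r\,\nu+o(1)$.
\end{lem}

\begin{proof}
Here $\delta$ denotes numbers that tend to zero with $\eps'$. Note that $k\le\delta d$. Let $(T',v')$ be a draw from the posterior, and let $\mathcal B$ be the event $|v^\top v'|>\nu\|v\|\sqrt{xd}$. We show that $\Pr(\mathcal B)\to0$.

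For nonempty $S\subseteq T$, put $a=|S|/k$ and $\bar Y_S=|S|^{-1/2}\sum_SY_i$. Given $T$, this vector is $N(0,(1+ax)I_d)$. For $S=\emptyset$ put $a=0$ and $\bar Y_S=0$. By a union bound over $2^k$ sets, the event
\[
\mathcal A=\{\|\bar Y_S\|^2\le(1+\delta)(1+ax)d\ \text{ for all }S\subseteq T\}
\]
has probability tending to one. Let $\Lambda(T',v')=\prod_{i\in T'}\exp\{k^{-1/2}Y_i^\top v'-\|v'\|^2/(2k)\}$ be the likelihood ratio against pure noise. Its prior average $\bar\Lambda$ is the density of the law of $Y$ with respect to pure noise, so $\Pr(\bar\Lambda<e^{-k})\le e^{-k}$. Bayes' formula gives
\begin{equation}\label{planting}
\Pr(\mathcal A\cap\mathcal B)\le e^{-k}+e^k\,\E\{1_{\mathcal A}1_{\mathcal B}\,\Lambda(T',v')\},
\end{equation}
where on the right $(T',v')$ is an independent draw from the \emph{prior}.

Let $S=T\cap T'$. The rows in $T'\setminus T$ are pure noise and do not enter $\mathcal A$ or $\mathcal B$, so their factors in $\Lambda$ integrate to one. Integrating next over $v'$ leaves
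\[
(1+ax)^{-d/2}\exp\Big\{\frac{ax\|\bar Y_S\|^2}{2(1+ax)}\Big\}\,\pi_S,
\]
where $\pi_S$ is the probability of $\mathcal B$ when $v'\sim N\{\sqrt a\,x\bar Y_S/(1+ax),\ xI_d/(1+ax)\}$. On $\mathcal A$, the factor before $\pi_S$ is at most $\exp\{dg(1+ax)/2+\delta d\}$. By convexity, $g(1+ax)\le ag(1+x)$. Moreover,
\[
\Pr(|S|=ak)\le2^k\{k/(cn)\}^{ak}\le\exp(-at_0d+\delta d).
\]
If $a\le a_0=\nu^2/(8x)$, the mean of $v'$ above has norm at most $\nu\sqrt{xd}/2$ on $\mathcal A$, and so $\pi_S\le2e^{-\nu^2d/8}$. For $a>a_0$ we use $\pi_S\le1$. The last term in (\ref{planting}) is therefore at most
\[
(k+1)e^{\delta d}\big[2e^{-\nu^2d/8}+e^{-a_0d\{t_0-g(1+x)/2\}}\big],
\]
which tends to zero for small $\eps'$.

Let $\Phi=\E(vv^\top/\|v\|^2\mid Y)$. The posterior draw $v'$ has the same marginal law as $v$, so $\|v'\|^2/(xd)\to1$. Hence $\E\|\Phi\|_F^2=\E\{(v^\top v')^2/(\|v\|^2\|v'\|^2)\}\le\nu^2+o(1)$. The claim follows from $\tr(\Pi\Phi)\le\sqrt r\,\|\Phi\|_F$.
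\end{proof}

We also need to pass from subspaces to matrices. Suppose that $L^\top=(\sqrt\theta I_r,\,B^\top)$ with $\|B\|=o(\sqrt\theta)$, and that $\ell(\widehat P)=O(1)$. Let $N_1$ and $N_2$ be the upper and lower blocks of $(I-\widehat P)L$. The range of $\widehat P$ is spanned by $\widehat PL$, and hence by $(\sqrt\theta I_r,\,\widehat B^\top)^\top$ with $\widehat B=(B-N_2)(I-N_1/\sqrt\theta)^{-1}$. This matrix $\widehat B$ is determined by $\widehat P$ alone, and
\begin{equation}\label{graph}
\|\widehat B-B\|_F^2\le\ell(\widehat P)+o(1).
\end{equation}
If the range of $\widehat P$ has no basis of this form, we set $\widehat B=0$.

\begin{proof}[Proof of Theorem~\ref{thm.lower}]
Let $d=p-r$ and $\tau=\sqrt\theta$. Take $L$ as above, where $B$ is $d\times r$ with i.i.d.\ $N(0,\tau/n)$ entries. Then $\|B\|^2=O_p(\tau)$, so $L$ satisfies (\ref{model}) with probability tending to one. By (\ref{graph}), to prove $R\ge\rho$ it suffices to show that every estimator has $\|\widehat B-B\|_F^2\ge\rho-o(1)$ with probability bounded away from zero.

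Fix $b>2$, $t_0>g(b)/2$ and a small $\nu>0$. Suppose that $t\ge t_0$ and that $\eps$ is small. Let $\eps'\le\eps$ solve $\eps'\log(1/\eps')=t_0\gamma$, and take integers $k\le m$ with $k/n\to\eps'$. Choose $z_0\ne0$ in the support of the law of $z_i$, and let $\mathcal D$ be the ball of radius $\nu\|z_0\|$ about $z_0$.

Place $m$ outliers at random positions. Of these, $m-k$ are zero vectors, which we reveal and discard. The others form a set $T$ and are
\[
X_i=Lz_i+\xi_i+k^{-1/2}(0,v^\top)^\top,\qquad v\sim N(0,(b-1)I_d),
\]
where $v$ is common to all of them and $z_i$ is drawn from its law conditioned on $\mathcal D$. Given $L$, the outliers are independent of the inliers, as required.

Reveal also the matrix $Z$ of all $n_0+k$ scores. Given $Z$, the set $T$ is uniform among the $k$-subsets of $\mathcal C=\{i:z_i\in\mathcal D\}$. With probability tending to one, $|\mathcal C|\ge cn$ for some $c>0$ depending on $\mathcal D$. The first $r$ coordinates carry no further information, and the others form the matrix
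\[
Y=ZB^\top+k^{-1/2}1_Tv^\top+\text{standard Gaussian noise}.
\]
Put $J=\{Z^\top Z+(n/\tau)I\}^{-1}$ and $q=k^{-1/2}JZ^\top1_T$. Given $(Z,Y,T,v)$, the matrix $B$ has mean $Y^\top ZJ-vq^\top$ and independent Gaussian rows with covariance $J$. Let $\Pi$ project onto the column space of the statistic $D=\widehat B-Y^\top ZJ$. Then
\begin{align}
\|\widehat B-B\|_F^2&\ge d\tr J+\{1-o_p(1)\}\|D+vq^\top\|_F^2-o_p(1)\nonumber\\
&\ge d\tr J+\|(I-\Pi)v\|^2\|q\|^2-o_p(1).\label{bayes}
\end{align}
With no planted group, the same calculation applies for any $(\gamma,\eps)$. It gives the lower bound $d\tr J\to r\gamma/(1-\eps)$, which proves (a).

With the planted group, $J^{-1}=n_0I+\sum_Tz_iz_i^\top+o_p(n)$. Therefore
\[
\tr J\ge\frac r{n_0}-\frac{(1+\nu)^2k\|z_0\|^2}{n_0^2}-o_p(n^{-1}),\qquad\|q\|^2\ge(1-C\eps)\frac{(1-\nu)^2k\|z_0\|^2}{n_0^2}.
\]
Apply Lemma~\ref{lem.hidden} with $x=b-1$, conditionally on $(Z,B)$, to the rows of $Y-ZB^\top$ in $\mathcal C$. By Markov's inequality, $\|\Pi v\|^2\le2\sqrt r\,\nu\|v\|^2$ with probability at least $1/2-o(1)$. Since $\|v\|^2/d\to b-1$, (\ref{bayes}) yields
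\begin{equation}\label{lower.final}
R(\gamma,\eps)\ge\frac{r\gamma}{1-\eps}+\frac{\gamma\eps'\|z_0\|^2}{(1-\eps)^2}\,(b-2-C\nu-C\eps),
\end{equation}
where $C$ depends only on $(b,r,z_0)$. For (b), take $t_0=t^*+\eta$. Since $2t_0>g(2)$, there is $b>2$ with $g(b)<2t_0$. Choosing $\nu$, and then $\eps_0$, small makes the last term positive.
\end{proof}

\section{Proof of Theorem~\ref{thm.mean}}\label{app.mean}

With $r=1$ and $z_i=1$, the matrix $Y$ in Appendix~\ref{app.lower} is a contaminated sample with mean $B$. So Theorem~\ref{thm.lower} and (\ref{lower.final}) hold for $R_{\rm mean}$, with $z_0=1$.

For the upper bounds, set aside $\lceil\sqrt n\rceil$ random observations, and let $\mu_0$ be their coordinatewise median. With probability tending to one, more than half of them are inliers and $\|\mu-\mu_0\|^2\le Cp\log n$. Let $\theta=n^2$. Replace each remaining observation by
\[
X_i^*=\big(\sqrt\theta+\xi_{i0},\ (X_i-\mu_0)^\top\big)^\top,
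\]
where the $\xi_{i0}$ are new independent $N(0,1)$ variables. Condition on the observations set aside and on $(\xi_{i0})_{i\in\cO}$. The new data follow (\ref{model}) with $r=1$, $z_i=1$, $\kappa=2$ and $L^\top=(\sqrt\theta,(\mu-\mu_0)^\top)$, and the limits $(\gamma,\eps)$ are unchanged. Apply XV-PCA and report $\widehat\mu=\mu_0+\widehat B$. Part (a) follows from (\ref{graph}) and Theorem~\ref{thm.upper}.

For (b), the first coordinate of $X_i^*=LL^+X_i^*+(I-P)X_i^*$ shows that
\[
L^+X_i^*-1=\theta^{-1/2}\big[\xi_{i0}-\{(I-P)X_i^*\}_1\big].
\]
By (\ref{transfer}) and (\ref{scores}), $\sum_\cO w_i(y_i-1)^2=o_p(n)$, and so $h_k\le m+o_p(n)$. Proposition~\ref{prop.upper} with $\bar t=\max(1,t)$ then gives, for small $\eps$,
\[
R_{\rm mean}(\gamma,\eps)\le\frac\gamma{1-\eps}+\frac{\gamma\eps}{(1-\eps)^2}\max\Big\{b-2+\frac\eta{20},\,0\Big\},
\]
where $g(b)=\eta+2tK/(K-1)$. Letting $\eps\to0$ and then $\eta\to0$ proves the upper bound.

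If $b(t)\le2$, the lower bound is Theorem~\ref{thm.lower}(a). Otherwise, apply (\ref{lower.final}) with $t_0=t$, so that $\eps'=\eps$, and with any $b\in(2,b(t))$. Let $\eps\to0$, then $\nu\to0$, and then $b\uparrow b(t)$. \qed

\begin{thebibliography}{99}\small

\bibitem{ac} Achlioptas, D. and Coja-Oghlan, A. (2008). Algorithmic barriers from phase transitions. {\it Proceedings of FOCS}.

\bibitem{bs} Bai, Z. and Silverstein, J. W. (2010). {\it Spectral Analysis of Large Dimensional Random Matrices}, 2nd ed. Springer.

\bibitem{bbp} Baik, J., Ben Arous, G., and P\'ech\'e, S. (2005). Phase transition of the largest eigenvalue for nonnull complex sample covariance matrices. {\it Annals of Probability}, 33(5), 1643--1697.

\bibitem{banks} Banks, J., Moore, C., Vershynin, R., Verzelen, N., and Xu, J. (2018). Information-theoretic bounds and phase transitions in clustering, sparse PCA, and submatrix localization. {\it IEEE Transactions on Information Theory}, 64(7).

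\bibitem{canonne} Canonne, C., Hopkins, S. B., Li, J., Liu, A., and Narayanan, S. (2023). The full landscape of robust mean testing: sharp separations between oblivious and adaptive contamination. {\it Proceedings of FOCS}.

\bibitem{cen} Cen, Z., Yan, H., and Cho, H. (2026). Divide-and-conquer is tail- and anomaly-robust: factor model estimation without moment constraints. arXiv:2611.10358.

\bibitem{cgr} Chen, M., Gao, C., and Ren, Z. (2018). Robust covariance and scatter matrix estimation under Huber's contamination model. {\it Annals of Statistics}, 46(5), 1932--1960.

\bibitem{cdg} Cheng, Y., Diakonikolas, I., and Ge, R. (2019). High-dimensional robust mean estimation in nearly-linear time. {\it Proceedings of SODA}.

\bibitem{dml} Chernozhukov, V., Chetverikov, D., Demirer, M., Duflo, E., Hansen, C., Newey, W., and Robins, J. (2018). Double/debiased machine learning for treatment and structural parameters. {\it Econometrics Journal}, 21(1), C1--C68.

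\bibitem{dm} Dalalyan, A. S. and Minasyan, A. (2022). All-in-one robust estimator of the Gaussian mean. {\it Annals of Statistics}, 50(2), 1193--1219.

\bibitem{dkk} Diakonikolas, I., Kamath, G., Kane, D., Li, J., Moitra, A., and Stewart, A. (2019). Robust estimators in high-dimensions without the computational intractability. {\it SIAM Journal on Computing}, 48(2), 742--864.

\bibitem{dkpp} Diakonikolas, I., Kane, D. M., Pensia, A., and Pittas, T. (2023). Nearly-linear time and streaming algorithms for outlier-robust PCA. arXiv:2305.02544.

\bibitem{donoho} Donoho, D. L. and Montanari, A. (2015). Variance breakdown of Huber (M)-estimators: $n/p\to m\in(1,\infty)$. arXiv:1503.02106.

\bibitem{even} Even, B., Giraud, C., and Verzelen, N. (2025). Computational lower bounds in latent models: clustering, sparse-clustering, biclustering. arXiv:2506.13647.

\bibitem{huber} Huber, P. J. (1964). Robust estimation of a location parameter. {\it Annals of Mathematical Statistics}, 35(1), 73--101.

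\bibitem{hh} Hung, H. and Huang, S. Y. (2023). On the efficiency-loss free ordering-robustness of product-PCA. arXiv:2302.11124.

\bibitem{hjhe} Hung, H., Jou, Z. Y., Huang, S. Y., and Eguchi, S. (2025). The $\phi$-PCA framework: a unified and efficiency-preserving approach with robust variants. arXiv:2510.13159.

\bibitem{hyh} Hung, H., Yeh, C. C., and Huang, S. Y. (2024). On the asymptotic properties of product-PCA under the high-dimensional setting. arXiv:2407.19725.

\bibitem{jlt} Jambulapati, A., Li, J., and Tian, K. (2020). Robust sub-Gaussian principal component analysis and width-independent Schatten packing. {\it Advances in Neural Information Processing Systems}, 33.

\bibitem{lesieur} Lesieur, T., De Bacco, C., Banks, J., Krzakala, F., Moore, C., and Zdeborov\'a, L. (2016). Phase transitions and optimal algorithms in high-dimensional Gaussian mixture clustering. arXiv:1610.02918.

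\bibitem{lly} Li, M., Li, Z., and Yao, J. (2026). Mean-shift PCA by knockoff mean. arXiv:2605.25460.

\bibitem{nz} Niles-Weed, J. and Zadik, I. (2020). The all-or-nothing phenomenon in sparse tensor PCA. arXiv:2007.11138.

\bibitem{op} Owen, A. B. and Perry, P. O. (2009). Bi-cross-validation of the SVD and the nonnegative matrix factorization. {\it Annals of Applied Statistics}, 3(2), 564--594.

\bibitem{vershynin} Vershynin, R. (2018). {\it High-Dimensional Probability}. Cambridge University Press.

\bibitem{xcm} Xu, H., Caramanis, C., and Mannor, S. (2013). Outlier-robust PCA: the high-dimensional case. {\it IEEE Transactions on Information Theory}, 59(1), 546--572.

\bibitem{ya} Yata, K. and Aoshima, M. (2010). Effective PCA for high-dimension, low-sample-size data with singular value decomposition of cross data matrix. {\it Journal of Multivariate Analysis}, 101(9), 2060--2077.

\end{thebibliography}
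\end{document}
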